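\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Her}{\mathbf{Her}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\ii}{\sqrt{-1}\,}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\title{\bfseries $\alpha$-Deformation, hyperbolic polynomials\\
and Griffiths' conjecture in rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
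Griffiths conjectured in 1969 that the Schur forms of a Griffiths positive
hermitian vector bundle are weakly positive.
We prove this for all bundles of rank at most three, in every degree and over a
base of any dimension. In arbitrary rank we prove it for every partition with at
most three rows.
We write a Schur form as a sum over permutations of products of traces, and we
deform the weights of the permutations as in the $\alpha$-determinant and the
$\alpha$-pfaffian.
The semigroup generated by this deformation preserves the hyperbolic polynomials
that are positive on positive definite $3$ by $3$ matrices.

\par\noindent
{\bfseries Mathematics Subject Classification}: Primary 32L05, Secondary 15A15, 05E05, 53C55.
\par\noindent
{\bfseries Key Words}: Griffiths positivity, Schur form, $\alpha$-determinant,
immanant, hyperbolic polynomial.
\end{abstract}

\section{Introduction}

Let $E$ be a hermitian holomorphic vector bundle of rank $r$ over a complex
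manifold $M$, and let $\Theta$ be $\sqrt{-1}/2\pi$ times its Chern curvature.
In a unitary frame, $\Theta$ is an $r$ by $r$ matrix of $(1,1)$-forms.
For a partition $\mu$ of $n$, the \emph{Schur form} of $E$ is
\begin{equation}\label{SchurForm}
S_\mu(\Theta)=\frac1{n!}\sum_{\sigma\in\fS_n}\chi^\mu(\sigma)
\prod_{j=1}^{\nu(\sigma)}\tr\bigl(\Theta^{\,l_j(\sigma)}\bigr).
\end{equation}
Here $\chi^\mu$ is the irreducible character of $\fS_n$, $\nu(\sigma)$ is the
number of cycles of $\sigma$, and the $l_j(\sigma)$ are their lengths.
By the Frobenius formula, \eqref{SchurForm} is the Schur function $s_\mu$
evaluated at $\Theta$. Thus $S_\mu(\Theta)=\det(c_{\mu'_i-i+j})$, where the $c_k$
are the Chern forms and $\mu'$ is the conjugate partition.
It equals $c_n$ for $\mu=(1^n)$ and the signed Segre form for $\mu=(n)$.
It vanishes if the number $\ell(\mu)$ of rows exceeds $r$.

At a point of $M$, write
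\begin{equation}\label{Curvature}
\Theta=\sum_{a,b}R_{ab}\,\ii dz_a\wedge d\bar z_b,
\end{equation}
where the $R_{ab}$ are $r$ by $r$ matrices with $R_{ab}^*=R_{ba}$.
The bundle is \emph{Griffiths positive} (resp.\ \emph{semipositive}) if, at every
point, $\sum\xi_a\bar\xi_bR_{ab}$ is positive definite (resp.\ non-negative
definite) for all $\xi\ne0$.
A real $(n,n)$-form is \emph{weakly positive} (resp.\ \emph{weakly semipositive})
if its restriction to each $n$-dimensional complex subspace of a tangent space is
a positive (resp.\ non-negative) multiple of the standard volume form.

\begin{conj}[\cite{Gr}]\label{ConjG}
If $E$ is Griffiths positive, then $S_\mu(\Theta)$ is weakly positive for every
partition $\mu$ with $\ell(\mu)\le r$ and $|\mu|\le\dim M$. \qed
\end{conj}

Griffiths stated this for a cone of polynomials in the Chern forms.
Fulton and Lazarsfeld \cite{FL} showed that the Schur polynomials span this cone,
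and they proved the numerical version of the conjecture for ample bundles.
The pointwise statement was proved for $c_2$ in \cite{Gr}, for the signed Segre
forms in \cite{Gu}, for certain push-forwards from flag bundles in \cite{DF}, and
for $c_1c_2-c_3$ in rank three in \cite{Fa}.
It is also known under stronger curvature assumptions, such as Nakano or dual
Nakano positivity \cite{Li,Fi,W1}.
Finski \cite{Fi} reformulated the problem in terms of positive maps between matrix
algebras. The closest earlier work is that of Wan \cite{W2}, who treats $c_3$ and
obtains the conjecture for bundles of rank three over threefolds.
To our knowledge the conjecture was not known in all degrees for any rank $r\ge2$.

Our first aim is the following theorem.

\begin{thm}\label{THM-Main}
Let $E$ have any rank $r$, and let $\mu$ be a partition with
$\ell(\mu)\le\min(r,3)$ and $|\mu|\le\dim M$.
If $E$ is Griffiths semipositive, then $S_\mu(\Theta)$ is weakly semipositive.
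If $E$ is Griffiths positive, then $S_\mu(\Theta)$ is weakly positive.
\end{thm}

\begin{cor}\label{COR-Main}
Conjecture \ref{ConjG} holds for all bundles of rank at most three, over complex
manifolds of any dimension. \qed
\end{cor}

Partitions with four or more rows are not decided here.
We recall an announcement in 2026 of a counterexample for $c_4$ in rank four, due
to Y.-H.~Du if our memory is right. We have not verified it and we do not use it.
If it is correct, Corollary \ref{COR-Main} covers all the ranks in which the
conjecture is true.

The second aim is to study a deformation that resembles one of Matsumoto \cite{M}.
He expands the pfaffian over permutations, with one trace for each cycle, and then
changes the weight of a permutation to $\alpha^{n-\nu(\sigma)}$, as in the
$\alpha$-determinant of \cite{V,ST}, or to a character.
In \cite[Section 5]{M} he deduces the positivity of a pfaffian from the location
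of the roots of a polynomial.
We apply the same deformation to an arbitrary homogeneous polynomial of a matrix,
and we iterate it infinitesimally. This gives a semigroup $e^{sD}$.
For $3$ by $3$ matrices the semigroup keeps the roots real
(Theorem \ref{THM-Flow}), and the sign of a Schur form is read off as $s\to\infty$.

Semigroups that preserve real-rootedness are a classical tool, the backward heat
flow being the basic example. For stability with respect to the positive orthant,
a flow by transpositions is treated in \cite{BBL}, and generators are studied
through colliding roots in \cite{We}. Our argument is of this kind.
Its main new step is an inequality for Lorentzian forms on hermitian matrices
(Lemma \ref{Lem-Key}).

The third aim is a Schur positivity theorem for hyperbolic polynomials that need
not come from a curvature (Theorem \ref{THM-Schur}).
In that generality we show that the bound of three rows is sharp.

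\section{Cycle expansions}

\subsection{Basic facts on polynomials of a matrix}

We use standard facts on Schur functions and Schur--Weyl duality, see \cite{Mac,FH}.
Let $p$ be a homogeneous polynomial of degree $n$ in the entries of an $r$ by $r$
matrix $X$. There is a unique endomorphism $A$ of $(\bC^r)^{\otimes n}$ that
commutes with $\fS_n$ and satisfies
\begin{equation}\label{Tensor}
p(X)=\tr(AX^{\otimes n}).
\end{equation}
For a partition $\mu$ of $n$, let $f^\mu$ be the degree of $\chi^\mu$, and define
\[
p^\mu(X)=\frac{f^\mu}{n!}\sum_{\sigma\in\fS_n}\chi^\mu(\sigma)\tr(A\sigma X^{\otimes n}),
\qquad
\Imm_\mu(p)=\sum_{\sigma\in\fS_n}\chi^\mu(\sigma)\tr(A\sigma).
\]
Then $p=\sum_{\ell(\mu)\le r}p^\mu$. The component $p^\mu$ is a linear combination
of matrix coefficients of the representation of $GL_r(\bC)$ with character $s_\mu$.
By Schur's lemma and the orthogonality relations,
\begin{equation}\label{Average}
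\int_{U(r)}p(WXW^*)\,dW=\sum_{\ell(\mu)\le r}\gamma_\mu(p)s_\mu(X),
\qquad
\gamma_\mu(p)=\int_{U(r)}p(U)\overline{s_\mu(U)}\,dU,
\end{equation}
where the Haar measure has mass one. Since $p^\mu(I)=\gamma_\mu(p)s_\mu(I)$, we have
\begin{equation}\label{ImmGamma}
\Imm_\mu(p)=\frac{n!}{f^\mu}\,s_\mu(I)\,\gamma_\mu(p)\qquad(\ell(\mu)\le r).
\end{equation}

\subsection{Definition of the $\alpha$-deformation}

For $p$ as in \eqref{Tensor} and $\alpha\in\bC$, define
\[
p^{[\alpha]}(X)=\sum_{\sigma\in\fS_n}\alpha^{n-\nu(\sigma)}\tr(A\sigma X^{\otimes n}),
\qquad
Dp=n(n-1)p-2\,\frac{d}{d\alpha}\,p^{[\alpha]}\Big|_{\alpha=0}.
\]

\begin{example}
Let $p(X)=\prod_{i=1}^nv_i^*Xv_i$ with $v_i\in\bC^r$.
Then $p^{[\alpha]}(X)$ is the $\alpha$-determinant of the matrix $(v_i^*Xv_j)$,
and $\Imm_\mu(p)$ is the immanant of the matrix $(v_i^*v_j)$. \qed
\end{example}

We identify a bilinear form $H$ on $r$ by $r$ matrices with the linear functional
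given by $H[B\otimes C]=H(B,C)$.
Let $E_{ij}$ be the matrix units and let $F=\sum_{i,j}E_{ij}\otimes E_{ji}$ be the flip.
Set
\[
D_X(H)=H[(X\otimes X)(1-F)].
\]
For invertible $g$, write $H^g(B,C)=H(gBg^*,gCg^*)$.
Since $F$ commutes with $g\otimes g$,
\begin{equation}\label{Congruence}
D_{gXg^*}(H)=D_X(H^g).
\end{equation}

\begin{prop}\label{Prop-D}
Let $H_X(B,C)=\partial_B\partial_Cp(X)$ be the Hessian of $p$ at $X$. Then
\begin{equation}\label{DHess}
Dp(X)=D_X(H_X).
\end{equation}
Moreover,
\begin{equation}\label{Eigen}
Dp^\mu=d(\mu)p^\mu,\qquad d(\mu)=n(n-1)-\sum_i\mu_i(\mu_i+1-2i).
\end{equation}
\end{prop}

\begin{proof}
The coefficient of $\alpha$ in $p^{[\alpha]}(X)$ is $\tr(ATX^{\otimes n})$, where
$T$ is the sum of all transpositions.
Because $A$ commutes with $\fS_n$, all the transpositions contribute equally, and
\[
H_X(B,C)=n(n-1)\tr\bigl(A\,(B\otimes C\otimes X^{\otimes(n-2)})\bigr).
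\]
This gives \eqref{DHess}.
On the irreducible representation indexed by $\mu$, the central element $T$ acts
by the sum of the contents of $\mu$. This sum is
$\frac12\sum_i\mu_i(\mu_i+1-2i)$, which gives \eqref{Eigen}.
\end{proof}

By \eqref{Congruence} and \eqref{DHess}, $D$ commutes with the substitutions
$X\mapsto gXg^*$.
If $p$ is real on hermitian matrices then so is $Dp$, because
$(X\otimes X)(1-F)$ is hermitian when $X$ is.

\subsection{Connection to Schur forms}

Let $\Her_r$ be the real vector space of $r$ by $r$ hermitian matrices.
Its cones of positive definite and of non-negative definite matrices are denoted
by $\Her_r^{>0}$ and $\Her_r^{\ge0}$.

Restrict $\Theta$ to an $n$-dimensional complex subspace of a tangent space, with
coordinates $z_1,\dots,z_n$, and let
$\Omega=\bigwedge_{a=1}^n(\ii dz_a\wedge d\bar z_a)$.
In the notation \eqref{Curvature}, define
\begin{equation}\label{Phi}
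\Phi:\Her_r\to\Her_n,\qquad \Phi(X)=\bigl(\tr(R_{ab}X)\bigr)_{1\le a,b\le n}.
\end{equation}
If $E$ is Griffiths semipositive, then $\Phi(vv^*)\in\Her_n^{\ge0}$ for all $v$,
so that $\Phi(\Her_r^{\ge0})\subset\Her_n^{\ge0}$.
If $E$ is Griffiths positive, then $\Phi(vv^*)\in\Her_n^{>0}$ for $v\ne0$.
The passage to $\Phi$ is as in \cite{Fi}.

\begin{prop}\label{Prop-Form}
Let $p(X)=\det\Phi(X)$. For every partition $\mu$ of $n$, the restriction of
$S_\mu(\Theta)$ to the subspace equals $\Imm_\mu(p)\,\Omega$.
\end{prop}

\begin{proof}
The entries of $\Theta$ commute. Hence $\Theta^{\otimes n}=n!\,A\,\Omega$ on the
subspace, for an endomorphism $A$ commuting with $\fS_n$. We have
\[
\tr(\Theta^{\otimes n}X^{\otimes n})=(\tr\Theta X)^n=n!\,\det\Phi(X)\,\Omega,
\]
so $A$ represents $p$ in the sense of \eqref{Tensor}.
Now insert $\prod_j\tr(\Theta^{\,l_j(\sigma)})=\tr(\Theta^{\otimes n}\sigma)$ in
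\eqref{SchurForm}.
\end{proof}

\section{Hyperbolic polynomials and the semigroup $e^{sD}$}

\subsection{Basic facts on hyperbolic polynomials}

A real homogeneous polynomial $p$ on $\Her_r$ is \emph{hyperbolic} if $p(I)>0$ and
$t\mapsto p(X+tI)$ has only real roots for every $X\in\Her_r$.
It is \emph{strictly hyperbolic} if, in addition, these roots are simple whenever
$X\notin\bR I$.
Let $\Lambda(p)$ be the connected component of $\{p\ne0\}$ containing $I$.
For an open convex cone $\Lambda$, a polynomial is \emph{$\Lambda$-stable} if it
has no zero in the tube $\Her_r+\ii\Lambda$.
We quote two classical results.

\begin{prop}[\cite{Ga,Nu}]\label{Prop-GN}
\begin{enumerate}
\item[\rm(i)] If $p$ is hyperbolic, then $\Lambda(p)$ is an open convex cone and
$p$ is $\Lambda(p)$-stable.
\item[\rm(ii)] The strictly hyperbolic polynomials of degree $n$ form an open
subset of the real homogeneous polynomials of degree $n$.
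Every hyperbolic polynomial of degree $n$ is a limit of them. \qed
\end{enumerate}
\end{prop}

Let $\cS_n(r)$ be the set of hyperbolic polynomials of degree $n$ that are positive
on $\Her_r^{>0}$.
By (i), these are exactly the real homogeneous $\Her_r^{>0}$-stable polynomials of
degree $n$ with $p(I)>0$.
By Hurwitz's theorem, the set $\overline\cS_n(r)=\cS_n(r)\cup\{0\}$ is closed.
Products of such polynomials are again of this kind, and $\det\in\cS_m(m)$.

If $\Psi:\Her_r\to\Her_m$ is linear and $\Psi(\Her_r^{\ge0})\subset\Her_m^{\ge0}$, then
\begin{equation}\label{Pullback}
q\in\cS_n(m)\quad\Longrightarrow\quad q\circ\Psi\in\overline\cS_n(r).
\end{equation}
Indeed, for $\delta>0$ the map $\Psi(X)+\delta(\tr X)I$ sends the tube into the
tube, and we may let $\delta\to0$.

The goal of this section is the following theorem.

\begin{thm}\label{THM-Flow}
For all $n$ and all $s\ge0$, the operator $e^{sD}$ maps $\cS_n(3)$ into itself.
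\end{thm}

The proof uses a description of multiple roots. It is a form of the localization
of Atiyah, Bott and G\aa rding \cite{ABG}.

\begin{lem}\label{Lem-Local}
Let $p$ be hyperbolic, and suppose that $t=0$ is a root of $p(X+tI)$ of
multiplicity $m\ge2$.
Then all derivatives of $p$ of order less than $m$ vanish at $X$.
For a suitable sign $\eta=\pm1$, the form
$H(B,C)=\eta\,\partial_B\partial_C\partial_I^{m-2}p(X)$ satisfies
\begin{equation}\label{Lorentz}
H(X,B)=0,\qquad H(Y,Y)>0,\qquad H(Y,Y)H(B,B)\le H(Y,B)^2
\end{equation}
for all $Y\in\Lambda(p)$ and $B\in\Her_r$.
\end{lem}

\begin{proof}
Let $k$ be the order of vanishing of $p$ at $X$, and let
\[
h(Z)=\lim_{\varepsilon\downarrow0}\varepsilon^{-k}p(X+\varepsilon Z)
\]
be the leading form. By Hurwitz's theorem $h$ is $\Lambda(p)$-stable.
In particular $h(I)\ne0$, so that $k=m$.
The homogeneity of $p$ gives $h(Z+aX)=h(Z)$ for all $a$.

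For $Z$ in the tube, the roots of $t\mapsto h(Z+tI)$ lie in the open lower half-plane.
By the Gauss--Lucas theorem, the quadratic form $Q=\partial_I^{m-2}h$ is therefore
$\Lambda(p)$-stable too. Its Hessian is $\eta H$, and it is invariant under
translation by $X$.
Stability implies that $Q$ has a constant non-zero sign on $\Lambda(p)$, which we
take as $\eta$.
It also implies that $t\mapsto Q(B+tY)$ has real roots, which is the last
inequality in \eqref{Lorentz}.
\end{proof}

\subsection{Proof of Theorem \ref{THM-Flow}: 1st step}

We begin with the sign of $Dp$ at definite matrices.

\begin{lem}\label{Lem-Definite}
If $p\in\cS_n(r)$, then $Dp\ge0$ on $\Her_r^{>0}$.
\end{lem}

\begin{proof}
Since $D$ commutes with the substitutions $X\mapsto gXg^*$, it suffices to show
that $Dp(I)\ge0$. We may assume $p(I)=1$.
For $B\in\Her_r$ we have $p(I+tB)=\prod_{j=1}^n(1+t\lambda_j)$ with real
$\lambda_j$, and $\lambda_j\ge0$ if $B\in\Her_r^{\ge0}$.
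Hence $\partial_Bp(I)=\sum\lambda_j=\tr(GB)$ for some $G\in\Her_r^{\ge0}$ with
$\tr G=n$, and
\[
\partial_B^2p(I)=\Bigl(\sum\lambda_j\Bigr)^2-\sum\lambda_j^2
\le\Bigl(1-\frac1n\Bigr)(\tr GB)^2 .
\]
If $(B_a)$ is an orthonormal basis of $\Her_r$, then $F=\sum_aB_a\otimes B_a$.
By \eqref{DHess},
\[
Dp(I)=n(n-1)-\sum_a\partial_{B_a}^2p(I)\ge n(n-1)-\Bigl(1-\frac1n\Bigr)\tr(G^2).
\]
This is non-negative, because $\tr(G^2)\le(\tr G)^2=n^2$.
\end{proof}

\subsection{Proof of Theorem \ref{THM-Flow}: 2nd step}

At indefinite matrices the sign is reversed.
This is the only step that uses the size three.

\begin{lem}\label{Lem-Key}
Let $X\in\Her_3$ have both a positive and a negative eigenvalue.
Let $H$ be a real symmetric bilinear form on $\Her_3$, extended complex bilinearly.
Assume that \eqref{Lorentz} holds for all $Y\in\Her_3^{\ge0}\setminus\{0\}$ and
$B\in\Her_3$. Then $D_X(H)<0$.
\end{lem}

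\begin{proof}
One of $X$ and $-X$ has exactly one negative eigenvalue, and $D_{-X}=D_X$.
The hypotheses on $Y$ are invariant under congruence.
By \eqref{Congruence} we may therefore assume that
\[
X=P-E_{ll},\qquad P=E_{11}+\dots+E_{kk},\qquad l=k+1,\quad k\in\{1,2\}.
\]

We first choose a good frame.
On the closed set $\{v\in\bC^l\ ;\ v^*Xv=-1\}$, consider the function
$v\mapsto H(vv^*,vv^*)$.
It is at least $c\|v\|^4$ for some $c>0$, so it attains a minimum.
The group $U(k,1)$ acts transitively on this set, and its elements $g$ satisfy
$gXg^*=X$. Replacing $H$ by $H^g$, which does not change $D_X(H)$, we may assume
that the minimum is attained at the basis vector $e_l$.

For $w\in\bC^k$, differentiate along the curve
$v=tw+\sqrt{1+t^2\|w\|^2}\,e_l$ at $t=0$. This gives
\[
H(E_{ll},B_w)=0,\qquad B_w=we_l^*+e_lw^*.
\]
By \eqref{Lorentz} with $Y=E_{ll}$, we get $H(B_w,B_w)\le0$.
Taking $w=e_i$ and $w=\ii e_i$ and adding, we obtain
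\begin{equation}\label{OffDiag}
H(E_{il},E_{li})\le0\qquad(1\le i\le k).
\end{equation}

Next, let $w$ be uniformly distributed on the unit sphere of $\bC^k$.
The mean of $ww^*\otimes ww^*$ is $(P\otimes P)(1+F)/(k(k+1))$, and
$H(ww^*,ww^*)>0$. Hence
\begin{equation}\label{Block}
H(P,P)+\sum_{i,j=1}^kH(E_{ij},E_{ji})>0.
\end{equation}

Finally, $H(X,\cdot)=0$ gives $H(X,X)=0$ and $H(E_{ll},E_{ll})=H(P,P)$. Therefore
\[
-D_X(H)=H[(X\otimes X)F]
=\sum_{i,j=1}^kH(E_{ij},E_{ji})+H(P,P)-2\sum_{i=1}^kH(E_{il},E_{li}).
\]
This is positive by \eqref{OffDiag} and \eqref{Block}.
\end{proof}

\subsection{Proof of Theorem \ref{THM-Flow}: final step}

Since $D=0$ for $n\le1$, let $n\ge2$.
Let $\cU\subset\cS_n(3)$ be the set of strictly hyperbolic polynomials that are
positive on $\Her_3^{\ge0}\setminus\{0\}$.
It is open among the real homogeneous polynomials of degree $n$.
It is also dense in $\cS_n(3)$: replace $p(X)$ by $p(X+\delta(\tr X)I)$ with a
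small $\delta>0$, and then use Proposition \ref{Prop-GN}\,(ii).

For $\varepsilon>0$, define
\[
D_\varepsilon=D+\varepsilon(\tr X)\partial_I .
\]
It suffices to prove that $e^{sD_\varepsilon}\cU\subset\cU$ for all $s\ge0$.
Indeed, passing to the limit then gives $e^{sD}\cS_n(3)\subset\overline\cS_n(3)$,
and $e^{sD}$ is injective.

Let $p_0\in\cU$ and $p_s=e^{sD_\varepsilon}p_0$. Suppose that $p_s$ leaves $\cU$.
As $\cU$ is open, there is a first time $s_0>0$ with $p:=p_{s_0}\notin\cU$.
The polynomial $p$ is non-zero and is a limit of elements of $\cU$, so
$p\in\cS_n(3)$. The next two claims show that $p\in\cU$, a contradiction.

\medskip
\noindent\emph{Claim 1: $p$ is positive on $\Her_3^{\ge0}\setminus\{0\}$.}

Suppose that $p(X)=0$ for some $X$ in this set, and write
\[
p_s(X+tI)=\sum_{j=0}^na_j(s)t^j .
\]
For $s<s_0$ all the roots are negative, so every $a_j(s)$ is positive.
Let $m\ge1$ be the least index with $a_m(s_0)\ne0$.
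For $t>0$, Lemma \ref{Lem-Definite} and the inequalities $a_j(s_0)\ge0$ give
\[
\sum_ja_j'(s_0)t^j=(D_\varepsilon p)(X+tI)\ge\varepsilon(\tr X)\,m\,a_m(s_0)\,t^{m-1}.
\]
Letting $t\downarrow0$, we see that the lowest non-zero coefficient on the left is
positive and has some index $j\le m-1$.
Thus $a_j(s_0)=0$ and $a_j'(s_0)>0$. This contradicts $a_j(s)>0$ for $s<s_0$.

\medskip
\noindent\emph{Claim 2: $p$ is strictly hyperbolic.}

Otherwise there is $X\ne0$ such that $t=0$ is a root of $p(X+tI)$ of multiplicity
$m\ge2$.
By Claim 1, the connected set $\Her_3^{\ge0}\setminus\{0\}$ lies in $\Lambda(p)$,
and neither $X$ nor $-X$ belongs to it.
Take $\eta$ and $H$ from Lemma \ref{Lem-Local}.
Then Lemma \ref{Lem-Key} applies, so $D_X(H)<0$. Consider
\[
u(s,t)=\eta\,\partial_t^{m-2}\,p_s(X+tI).
\]
We have $u(s_0,t)=\frac12H(I,I)t^2+O(t^3)$.
In $\partial_I^{m-2}(D_\varepsilon p)(X)$, every term with fewer than $m$
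derivatives on $p$ vanishes. By \eqref{DHess} it follows that
\[
\partial_su(s_0,0)=D_X(H).
\]
Hence, for real $t$ and $\tau>0$,
\[
u(s_0-\tau,t)=\tfrac12H(I,I)\,t^2+|D_X(H)|\,\tau+O(|t|^3+\tau|t|+\tau^2).
\]
This is positive for all sufficiently small $|t|$ and $\tau>0$.
On the other hand, $u(s_0-\tau,\cdot)$ has two roots that tend to $0$ as
$\tau\to0$. They are real by Rolle's theorem, because $p_{s_0-\tau}$ is hyperbolic.
This contradiction proves Claim 2, and with it Theorem \ref{THM-Flow}. \qed

\section{Positivity of Schur forms}

We first state the result for hyperbolic polynomials.

\begin{thm}\label{THM-Schur}
Let $r\ge1$ and $p\in\overline\cS_n(r)$.
Then $\Imm_\mu(p)\ge0$ for every partition $\mu$ of $n$ with $\ell(\mu)\le3$.
\end{thm}

We derive it from the case of a rectangle.

\begin{lem}\label{Lem-Rect}
If $p\in\overline\cS_{3a}(3)$, then $\gamma_{(a,a,a)}(p)\ge0$.
\end{lem}

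\begin{proof}
We may assume $p\ne0$. Write $\rho=(a,a,a)$.
Let $\mu$ be a partition of $3a$ with at most three rows, and let $x_i=\mu_i-a$.
Then $x_1\ge x_2\ge x_3$ and $x_1+x_2+x_3=0$, so \eqref{Eigen} gives
\[
d(\rho)-d(\mu)=x_1^2+x_2^2+x_3^2+2(x_1-x_3).
\]
This is positive unless $\mu=\rho$. Therefore
\[
\gamma_\rho(p)=p^\rho(I)=\lim_{s\to\infty}e^{-sd(\rho)}\,(e^{sD}p)(I),
\]
and the right-hand side is non-negative by Theorem \ref{THM-Flow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM-Schur}]
By \eqref{ImmGamma}, for $r\ge3$ we have to show that $\gamma_\mu(p)\ge0$.

Suppose first that $r=3$.
Let $a=\mu_1$ and $\mu^*=(\mu_1-\mu_3,\ \mu_1-\mu_2,\ 0)$.
For $U\in U(3)$ we have $s_{\mu^*}(U)=(\det U)^a\,\overline{s_\mu(U)}$.
The polynomial
\[
\Delta(X)=X_{11}^{\mu_2-\mu_3}\,(X_{11}X_{22}-X_{12}X_{21})^{\mu_1-\mu_2}
\]
is the diagonal matrix coefficient of a unit highest weight vector in the
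representation $\mu^*$.
So the mean of $\Delta_W(X)=\Delta(WXW^*)$ over $W\in U(3)$ is
$s_{\mu^*}(X)/s_{\mu^*}(I)$. By \eqref{Average},
\[
\gamma_\mu(p)=s_{\mu^*}(I)\int_{U(3)}\gamma_{(a,a,a)}(p\,\Delta_W)\,dW .
\]
Each $p\,\Delta_W$ belongs to $\overline\cS_{3a}(3)$ by \eqref{Pullback}.
Hence $\gamma_\mu(p)\ge0$ by Lemma \ref{Lem-Rect}.

Suppose next that $r>3$.
For $W\in U(r)$ and $Y\in\Her_3$, let $p_W(Y)=p(W(Y\oplus0)W^*)$.
By \eqref{Pullback}, $p_W\in\overline\cS_n(3)$.
Setting $X=Y\oplus0$ in \eqref{Average} and comparing the coefficients of
$s_\mu(Y)$, we find
\[
\gamma_\mu(p)=\int_{U(r)}\gamma_\mu(p_W)\,dW\ge0 .
\]

If $r<3$, regard $p$ as a function of the upper left $r$ by $r$ corner of a $3$ by
$3$ matrix. It then belongs to $\overline\cS_n(3)$.
The endomorphism $A$ in \eqref{Tensor} is only extended by zero, so $\Imm_\mu(p)$
does not change.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM-Main}]
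Let $n=|\mu|$. Fix an $n$-dimensional complex subspace of a tangent space, and let
$\Phi$ be as in \eqref{Phi}.
If $E$ is Griffiths semipositive, then $\det\Phi\in\overline\cS_n(r)$ by
\eqref{Pullback}. The first assertion follows from Proposition \ref{Prop-Form} and
Theorem \ref{THM-Schur}.

If $E$ is Griffiths positive, compactness of the unit sphere gives $\delta>0$ such
that $\Phi_0(X)=\Phi(X)-\delta(\tr X)I_n$ still maps $\Her_r^{\ge0}$ into
$\Her_n^{\ge0}$. Expanding in principal minors, we have
\[
\det\Phi(X)=\sum_{J\subset\{1,\dots,n\}}(\delta\tr X)^{n-\#J}\det\Phi_0(X)_J .
\]
Every summand belongs to $\overline\cS_n(r)$, so it contributes a non-negative
amount to $\Imm_\mu(\det\Phi)$. The summand with $J=\emptyset$ contributes
\[
\delta^n\sum_{\sigma\in\fS_n}\chi^\mu(\sigma)\,r^{\nu(\sigma)}
=\delta^n\,n!\,s_\mu(I_r),
\]
which is positive because $\ell(\mu)\le r$.
\end{proof}

\begin{example}
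Let $E$ be Griffiths positive of rank $r\le3$.
By Pieri's rule, every monomial in $c_1,\dots,c_r$ of degree at most $\dim M$ is
weakly positive.
This includes $c_2^2$ in rank two, and $c_2c_3$ and $c_3^2$ in rank three.

The component of degree $n$ of $\det(I-\alpha\Theta)^{-1/\alpha}$ is
\[
\frac1{n!}\sum_{\sigma\in\fS_n}\alpha^{n-\nu(\sigma)}\prod_j\tr\bigl(\Theta^{\,l_j(\sigma)}\bigr)
=\sum_{|\mu|=n}\frac{f^\mu}{n!}\prod_{(i,j)\in\mu}\bigl(1+\alpha(j-i)\bigr)\,S_\mu(\Theta).
\]
It is therefore weakly semipositive for $0<\alpha\le\frac12$, for $\alpha=1$, and
for $\alpha=-1/m$ with $m=1,2,\dots$. \qed
\end{example}

A homogeneous symmetric polynomial in $r$ variables may be evaluated at the
eigenvalues of a matrix in $\Her_r$.
In this way Theorem \ref{THM-Schur} and \eqref{ImmGamma} give the following result.
For negative answers to several questions on the Schur expansions of stable
polynomials, see \cite[Appendix C]{Sr}.

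\begin{cor}\label{COR-Sym}
Let $q$ be a real homogeneous symmetric polynomial that is positive on
$(0,\infty)^r$. Assume that $t\mapsto q(\lambda_1+t,\dots,\lambda_r+t)$ has only
real roots for all $\lambda\in\bR^r$.
Then the coefficient of $s_\mu$ in $q$ is non-negative whenever
$\ell(\mu)\le\min(r,3)$. \qed
\end{cor}

\begin{remark}
Three rows cannot be replaced by four in Theorem \ref{THM-Schur} or in Corollary
\ref{COR-Sym}. In four variables, let
\begin{align*}
q&=e_2^2+e_1e_3-4e_4\\
&=m_{(2,2)}+3m_{(2,1,1)}+6m_{(1^4)}
=s_{(2,2)}+2s_{(2,1,1)}-2s_{(1^4)},
\end{align*}
where $e_k$ and $m_\mu$ are the elementary and the monomial symmetric polynomials.
Then $q$ is positive on $(0,\infty)^4$.
With $y_i=2(\lambda_i+\lambda_4)-e_1$ for $i=1,2,3$, a direct expansion shows that
\[
16\,q=\phi'(e_1^2),\qquad \phi(z)=(z-y_1^2)(z-y_2^2)(z-y_3^2).
\]
The $y_i$ do not change when the same $t$ is added to all the $\lambda_j$, and the
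two roots of $\phi'$ are real and non-negative.
So $q$ satisfies the hypotheses of Corollary \ref{COR-Sym}, while its coefficient
of $s_{(1^4)}$ is negative.
We do not claim that this $q$ comes from a curvature. \qed
\end{remark}

\end{document}
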